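\documentclass[11pt, letterpaper]{amsart}
\usepackage{amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\step}[1]{\medskip\noindent\underline{#1}}

\title{Nonlinear Stability of the Direct Cascade for the Kinetic MMT Model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Majda--McLaughlin--Tabak model was designed to test the Kolmogorov--Zakharov spectra of wave turbulence. We prove that the spectrum which carries energy to high frequencies is a nonlinearly and asymptotically stable solution of the associated kinetic equation, for $\alpha=\frac12$ and $\beta$ in an open interval containing $(-\frac34,0]$. Perturbations are small in a scale invariant norm and need not decay. In the standard case $\beta=0$, they need not be even either. The proof rests on a coercivity property of the linearized collision operator, which holds although the spectrum is far from equilibrium.
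\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Wave turbulence theory predicts that a weakly nonlinear dispersive system, fed with energy at large scales, settles on a Kolmogorov--Zakharov (KZ) spectrum. This is a power law which solves the kinetic wave equation and carries a constant flux of energy to small scales. The MMT model \cite{MMT} was built to test this prediction.

The prediction only makes sense if the KZ spectrum attracts nearby solutions of the kinetic equation. Our purpose is to prove that it does.

\subsection{The MMT model and its direct cascade}

The model reads
$$
i\partial_t\psi=|D|^\alpha\psi\pm|D|^{\beta/4}\big(\big||D|^{\beta/4}\psi\big|^2|D|^{\beta/4}\psi\big),\qquad x\in\R .
$$
We make the usual choice $\alpha=\frac12$ and write $\omega=|k|^{1/2}$. Up to a constant factor, the kinetic equation is
\begin{equation}\label{KWE}\tag{KWE}
\begin{split}
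\partial_tn=\mathcal C(n)=\int_{\R^3}&|kk_1k_2k_3|^{\beta/2}\,nn_1n_2n_3\Big(\frac1n+\frac1{n_3}-\frac1{n_1}-\frac1{n_2}\Big)\\
&\delta(k_1+k_2-k_3-k)\,\delta(\omega_1+\omega_2-\omega_3-\omega)\,dk_1\,dk_2\,dk_3 ,
\end{split}
\end{equation}
with $n_i=n(t,k_i)$ and $\omega_i=|k_i|^{1/2}$. The KZ spectrum of the direct cascade is
$$
n_*=\omega^{-\nu},\qquad \nu=2+\tfrac43\beta,\qquad\text{and we set}\quad\lambda=3-\nu .
$$
We assume throughout that $|\beta|<\frac34$, or equivalently $1<\nu<3$. Then $n_*$ carries a positive energy flux $P$, and the time scale of the collisions at frequency $\omega$ is $\omega^\lambda$, with $\lambda>0$. At $\beta=-\frac34$, the spectrum merges with a Rayleigh--Jeans equilibrium and the flux changes sign. The symmetry $n\mapsto\rho\,n(\rho^2t,k)$ gives the spectra of all other positive fluxes. In the most studied case $\beta=0$, we have $n_*=|k|^{-1}$ and $\lambda=1$.

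\subsection{The direct cascade in the physics literature}

The simulations of \cite{MMT} produced a spectrum steeper than $n_*$. This was later attributed to coherent structures \cite{ZGPD}, and to an instability which breaks spatial homogeneity \cite{NRZ}. On the other hand, the KZ exponent is observed when the inertial range is wide enough \cite{DB}.

The kinetic equation itself was simulated by Tibone, Krstulovic and Onorato \cite{TKO}. They found convergence to the KZ spectra, and pointed out that the stability of these spectra had not been demonstrated. Our result shows that, in the range of $\beta$ which it covers, departures from $n_*$ cannot be due to an instability of the homogeneous kinetic equation.

\subsection{Mathematical results on Kolmogorov--Zakharov spectra}

Germain, La and Zhang \cite{GLZ} proved that \eqref{KWE} is locally well posed for even data, discovered a nonlinear smoothing effect, and raised the question of global solutions. We use their symmetric form of the collision operator, and our dissipation comes from the same interactions as their smoothing effect. Their function spaces do not contain $n_*$. For the derivation of the kinetic equation, we refer to Vassilev \cite{V}.

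The study of KZ spectra through the Mellin symbol of the linearized operator goes back to Balk and Zakharov \cite{BZ}. The rigorous results closest to ours concern the \emph{inverse} cascade of the isotropic kinetic equation for the three-dimensional Schr\"odinger equation. Escobedo, Mischler and Vel\'azquez constructed the linearized flow and local solutions \cite{EMV1,EMV2}. Collot, Dietert and Germain \cite{CDG} proved stability for the stationary problem. Very recently, Wang \cite{W} obtained global nonlinear stability, building on the fundamental solution of \cite{EMV1}; see also \cite{CNK}. For that equation, the collision integral does not converge on the \emph{direct} cascade \cite{CDG}. Global stability is also known for some Rayleigh--Jeans equilibria \cite{GLM,EM}, where the H-theorem gives a sign to the linearized operator.

The H-theorem gives no such sign around a KZ spectrum. Moreover, the linearization of \eqref{KWE} at $n_*$ has positive order, so that the problem is quasilinear. We will not construct a fundamental solution. Instead, we show that the linearized operator is nevertheless dissipative.

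\subsection{Main results and plan of the article}

In Section~\ref{secfirst}, we set $n=n_*(1+f)$ and write \eqref{KWE} as
$$
\omega^\lambda\partial_tf=Lf+\mathcal N(f),
$$
where $\mathcal N$ is at least quadratic and $L$ is a Mellin multiplier:
$$
L\omega^\zeta=-\Sigma(\zeta)\,\omega^\zeta,\qquad L(\operatorname{sgn}(k)\,\omega^\zeta)=-\Sigma^-(\zeta)\operatorname{sgn}(k)\,\omega^\zeta .
$$
We also define there the energy flux $\Pi(t,\omega)$ through the frequency $\omega$.

\medskip

Section~\ref{secsymbol} is the core of the paper. It establishes the following positivity property.

\begin{theorem}\label{thmlinear}
There exists $\beta_*\in(0,\frac34)$ such that, if $-\frac34<\beta<\beta_*$,
\begin{equation}\label{S}
\Re\Sigma(i\xi)\gtrsim\min(\xi^2,1)\qquad\text{for all }\xi\in\R .
\end{equation}
If $|\beta|<\beta_*$, then also $\Re\Sigma^-(i\xi)\gtrsim1$.
\end{theorem}

Section~\ref{seclinear} deduces estimates for the linearized flow, and Section~\ref{secnonlinear} proves our main result. We denote by $\|f\|_U$ the supremum of $\|f\|_{H^1(I)}$ over all intervals $I$ of length one in the variable $x=\log\omega$.

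\begin{theorem}\label{thmmain}
Let $-\frac34<\beta<\beta_*$ and $0\le\gamma<\frac12$. There exist $\varepsilon_0,\varepsilon_1,\delta,C>0$ with the following property. Let $n_0=n_*(1+f_0)$ be even, with $f_0$ of class $C^2$ for $k\neq0$ and
\begin{equation}\label{data}
\sum_{j=0}^2|(\omega\partial_\omega)^jf_0|\le\varepsilon\,(1+\omega^\lambda)^{-\gamma},\qquad\varepsilon\le\varepsilon_0 .
\end{equation}
Then \eqref{KWE} has a global positive solution $n=n_*(1+f)$ with data $n_0$ such that, for all $t,\omega>0$,
\begin{equation}\label{decay}
\Big|\frac n{n_*}-1\Big|+\Big|\frac\Pi P-1\Big|\le\frac{C\varepsilon}{(1+t)^\gamma}\min\Big(1,\frac{\omega^\lambda}t\Big)^\delta .
\end{equation}
It is the only solution with these data which satisfies $\sup_t\|f(t)\|_U\le\varepsilon_1$ and
\begin{equation}\label{BC}
\int_0^T\!\!\int_0^\infty\omega^{-2\lambda\delta}\big(|f|^2+|\omega\partial_\omega f|^2\big)\frac{d\omega}\omega\,dt<\infty\qquad\text{for all }T>0 .
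\end{equation}
If $|\beta|<\beta_*$, and in particular if $\beta=0$, all this holds without assuming that $n_0$ is even.
\end{theorem}

Condition \eqref{BC} is a boundary condition at $k=0$. It prescribes the rate at which energy is injected: by \eqref{decay}, $\Pi(t,0^+)=P$ for all $t>0$.

For $\gamma=0$, the assumption \eqref{data} is scale invariant and requires no decay at $0$ or at $\infty$. The solution remains uniformly close to $n_*$, forgets its data behind the front $\omega\sim t^{1/\lambda}$, and converges there to the KZ spectrum selected by the injected flux. For $\gamma>0$, the convergence is uniform in $\omega$. Taking $f_0$ constant describes the response of a cascade to a change of flux.

\begin{corollary}\label{corfront}
If $-\frac34<\beta<\beta_*$ and $\rho$ is close enough to $1$, then \eqref{KWE} has a self-similar solution $n=\omega^{-\nu}\Phi(\omega^\lambda/t)$ with $\Phi(0^+)=1$ and $\Phi(\infty)=\rho$.
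\end{corollary}

\subsection{Perspectives}

\noindent\underline{Other values of $\beta$.} We prove Theorem~\ref{thmlinear} by explicit inequalities for $\beta\le0$ (for $\beta=0$ in the odd case). The number $\beta_*$ then comes from a continuity argument, and is not computed. The rest of the proof applies to even data for any $|\beta|<\frac34$ such that \eqref{S} holds. It would be interesting to prove \eqref{S} in this whole range.

\step{The inverse cascade.} For $\beta=0$, perturbations of the other KZ spectrum are expected to reach $k=0$ in finite time. Our estimates do not cover this situation.

\step{Large data.} The global solutions constructed here are close to $n_*$ and have infinite energy. We do not address large perturbations, nor global existence for data of finite energy.

\subsection{Notations} The constants implicit in $\lesssim$ and $\sim$ may depend on $\beta$, $\gamma$ and $\delta$, but never on time. We set $\langle\xi\rangle=(1+\xi^2)^{1/2}$ and $\|f\|_{H^s_z}=\|e^{-zx}f\|_{H^s(\R)}$. Two exponents will be used repeatedly:
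$$
\kappa=\frac{\nu+2}4,\qquad\sigma=\frac\nu8 .
$$

\section{First properties of the equation}\label{secfirst}

\subsection{Resonant quartets}

For $u\in(0,1)$, let
$$
a=1+u,\qquad b=u+u^2,\qquad c=u,\qquad d=1+u+u^2 .
$$
Then $c<b<a<d$, $d\ge3c$, and
$$
a+b=c+d,\qquad a^2+b^2+c^2=d^2,\qquad ab=c(a+b).
$$
The letters $m,m'$ will run over $\{a,b,c,d\}$, with the signs $\epsilon_a=\epsilon_b=-1$ and $\epsilon_c=\epsilon_d=1$. The nontrivial resonances are the quartets of wave numbers $\pm\ell^2(a^2,b^2,-c^2,d^2)$, $\ell>0$. For even $n$, viewed as a function of $\omega$, the formula of \cite[Section 3.4]{GLZ} reads
\begin{equation}\label{rep}
\omega\,\mathcal C(n)(\omega)=\int_0^1\sum_m\frac{\epsilon_m}m\bigg[(\ell^4abcd)^{\beta+1}\prod_{m'}n(\ell m')\sum_{m'}\frac{\epsilon_{m'}}{n(\ell m')}\bigg]_{\ell=\omega/m}du .
\end{equation}
This fixes the constant factor in \eqref{KWE}.

The computation in \cite{GLZ} treats each configuration of signs of the wave numbers separately. Thus \eqref{rep} also holds when $n$ is not even, provided the mode $c$ is taken on the opposite side of $k=0$ from $a,b,d$. In that case all unknowns have two components, one for each side. We leave this implicit in the notation.

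\subsection{The equation in logarithmic variables}

Let $n=n_*N$, $x=\log\omega$, and $N_m=N(y+\log m)$. Define
$$
G(u)=(abcd)^{-\kappa}\sim u^{-1-\nu/2},\qquad\mathcal T_u[N](y)=\sum_m\epsilon_mm^\nu\prod_{m'\ne m}N_{m'},
$$
and, for a function $\Theta_u(y)$,
$$
\mathcal R\Theta(x)=\int_0^1G\sum_m\epsilon_m\,m\,\Theta_u(x-\log m)\,du .
$$
Since $\beta+1-\nu=-\kappa$ and $\nu-4\kappa=-2$, formula \eqref{rep} turns \eqref{KWE} into
\begin{equation}\label{Neq}
e^{\lambda x}\partial_tN=\mathcal Q(N):=\mathcal R\,\mathcal T[N].
\end{equation}
We have $\mathcal T_u[1]=D$, where
$$
D=\sum_m\epsilon_mm^\nu,\qquad0<D\lesssim u^2,
$$
the positivity coming from convexity. Since $\sum\epsilon_mm=0$, it follows that $\mathcal Q(1)=0$.

Next, we write
\begin{equation}\label{Tsplit}
\begin{split}
\mathcal T_u[N]={}&a^\nu N_bN_c(N_a-N_d)+(d^\nu-a^\nu)N_aN_bN_c\\
&+c^\nu N_aN_bN_d-b^\nu N_aN_cN_d .
\end{split}
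\end{equation}
As $\log(d/a)\sim u^2$, the $L^2$ norm of $\mathcal T_u[N]$ on any unit interval is $\lesssim(u^2+u^\nu)\|N\|_U^3$. Therefore the integral defining $\mathcal Q(N)$ converges absolutely in $L^2_{loc}$ if $\|N\|_U<\infty$. By a \emph{solution}, we mean a function $N$, bounded in $U$, such that
$$
e^{\lambda x}(N(t)-N(0))=\int_0^t\mathcal Q(N(t'))\,dt'\qquad\text{in }L^2_{loc}(\R).
$$

\subsection{The energy flux}

The energy density with respect to $dx$ is, up to a constant, $\omega^3n=e^{\lambda x}N$. It satisfies $\partial_t(e^{\lambda x}N)+\partial_x\Pi=0$, where
\begin{equation}\label{flux}
\Pi(x)=\int_0^1G\int_\R\mathcal T_u[N](y)\,k_u(x-y)\,dy\,du,\qquad k_u(y)=\sum_m\epsilon_m\,m\,\mathbf 1_{y<\log m}.
\end{equation}
If $n$ is not even, the density and the flux are averaged over the two sides.

The function $k_u$ equals $-c$, $u^2$, $d$ on the three successive intervals between $\log c$, $\log b$, $\log a$, $\log d$, and vanishes elsewhere. Hence $\|k_u\|_{L^1}\lesssim u^2\log(2/u)$. For $N=1$, the flux is the constant
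$$
P=\int_0^1GD\sum_m\epsilon_m\,m\log m\,du>0 .
$$

\subsection{The linearized operator}

Let $L$ be the differential of $\mathcal Q$ at $N=1$, and set
$$
\tau_m=m^{\nu-1}-\epsilon_m\frac Dm .
$$
The linear part of $\mathcal T_u[1+f]$ is $-\sum\epsilon_m\tau_m\,m\,f_m$. Therefore
\begin{equation}\label{symbol}
\Sigma(\zeta)=\int_0^1G\,A(\zeta)B(1-\zeta)\,du,
\end{equation}
where
$$
A(\zeta)=\sum_m\epsilon_m\tau_mm^{1+\zeta},\qquad B(\zeta)=\sum_m\epsilon_mm^\zeta .
$$
The odd symbol $\Sigma^-$ is obtained by reversing the sign of the term $m=c$ in both $A$ and $B$. Since $A(0)=-3D$ and $B(1)=0$,
\begin{equation}\label{origin}
\Sigma(0)=0,\qquad\Sigma'(0)=3P>0 .
\end{equation}

\section{Positivity of the linearized collision operator}\label{secsymbol}

\subsection{Behavior of the symbol at infinity}

\begin{lemma}\label{lemgarding}
The function $\Sigma$ is analytic in $(\zeta,\nu)$ for $|\Re\zeta|<\frac14$ and $1<\nu<3$. For $\zeta=z+i\xi$ with $|z|\le\frac18$, and locally uniformly in $\nu$,
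$$
\int_0^1G\big(|A(\zeta)|^2+|B(1-\zeta)|^2\big)du\lesssim\langle\xi\rangle^{2\sigma},\qquad\Re\Sigma(\zeta)\ge C^{-1}\langle\xi\rangle^{2\sigma}-C .
$$
The same holds in the odd case.
\end{lemma}

\begin{proof}
Uniformly in $\xi$, and in both the even and odd cases,
\begin{align*}
A(\zeta)&=a^{\nu+\zeta}\big((d/a)^{i\xi}-1\big)+O(u^{1-|z|}),\\
B(1-\zeta)&=a^{1-\zeta}\big((d/a)^{-i\xi}-1\big)+O(u^{1-|z|}).
\end{align*}
The error terms are bounded in $L^2(G\,du)$ because $\nu<3$ and $|z|<\frac14$. Taking $\log(d/a)\sim u^2$ as the integration variable gives
\begin{equation}\label{frac}
\int_0^1G\,|(d/a)^{i\xi}-1|^2\,du\sim\min(\xi^2,|\xi|^{2\sigma}).
\end{equation}
The product of the two main terms is $a^{\nu+1}|(d/a)^{i\xi}-1|^2$, and the lemma follows.
\end{proof}

\subsection{Completing a square}

In this subsection and the next, $-\frac34<\beta\le0$, so that
$$
\theta:=\nu-1\in(0,1],\qquad\kappa=\tfrac34+\tfrac\theta4 .
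$$
Let $\varphi_{mm'}=1-\cos(\xi\log(m/m'))$. For real numbers $A_m$ and $B_m$,
\begin{equation}\label{pairs}
\Re\Big[\sum A_mm^{i\xi}\sum B_mm^{-i\xi}\Big]=\sum A_m\sum B_m-\sum_{\{m,m'\}}(A_mB_{m'}+A_{m'}B_m)\varphi_{mm'},
\end{equation}
where the last sum runs over the six pairs. This represents $\Re\Sigma(i\xi)$ as the integral of $1-\cos(\xi\log r)$ against a kernel in the ratio $r=m/m'$.

That kernel is not positive. Indeed, the ratio $d/c$ has a critical point at $u=1$, and the pair $\{c,d\}$ creates a negative singularity at $r=3$. We remove this pair by subtracting a square. With $\mu=\frac12(\tau_c+\tau_d)$, identity \eqref{pairs} gives
\begin{equation}\label{square}
\Re[A(i\xi)B(1-i\xi)]=\mu|B(1+i\xi)|^2-\sum_{\{m,m'\}}\epsilon_m\epsilon_{m'}mm'(\tau_m+\tau_{m'}-2\mu)\varphi_{mm'} .
\end{equation}

The square has the right sign. Using $a^\nu+b^\nu\ge d^{\theta-1}(d^2-c^2)$, $c^{\nu+1}\le c^2d^\theta$ and $d\ge3c$,
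$$
2cd\mu=(c+d)(a^\nu+b^\nu)-c^{\nu+1}-d^{\nu+1}\ge c\,d^{\theta-1}(d^2-2cd-c^2)>0 .
$$

Set $X=\tau_a-\tau_d$ and $Y=\tau_b-\tau_c$. The remaining terms of \eqref{square} are
$$
bd\,Y\varphi_{bd}+ac\,X\varphi_{ac}-ab\,(X+Y)\varphi_{ab},
$$
together with the images of the first two under the exchange of $a$ and $b$. For fixed $\xi$, each of the five is $O(u^2)$, and hence integrable against $G\,du$.

After multiplication by $G$, these terms are homogeneous of degree $-1$ in the quartet. We may thus rescale it so that
\begin{equation}\label{vparam}
a=v=\frac1u,\qquad b=1,\qquad c=1-\eta,\qquad d=v+\eta,\qquad\text{where }\eta=\frac1{1+v}.
\end{equation}
Then $abcd=d(d-1)$, and $G\,du$ is replaced by $w\,dv$, with $w=\eta\,(d(d-1))^{-\kappa}$. Exchanging $a$ and $b$ amounts to $v\mapsto1/v$. So the terms in $\varphi_{bd}$ and $\varphi_{ac}$ are integrated over $v\in(0,\infty)$, and the term in $\varphi_{ab}$ over $v\in(1,\infty)$. The three ratios are $d$, $v+1$ and $v$ respectively. Defining $v_r\in(0,r)$ by $d(v_r)=r$, we arrive at
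\begin{equation}\label{lowerbound}
\Re\Sigma(i\xi)\ge\int_1^\infty K(r)\,(1-\cos(\xi\log r))\,dr,
\end{equation}
where
$$
K(r)=r\Big[\frac{wY}{1-\eta^2}\Big](v_r)+[wvcX](r-1)-r\,[w(X+Y)](r).
$$

\subsection{The remaining kernel is positive}

\begin{lemma}\label{lemK}
If $0<\theta\le1$, then $K(r)>0$ for all $r>1$.
\end{lemma}

\begin{proof}
\noindent\underline{Integral representations.} For $\rho\in[0,1]$, let
$$
M_\rho(v)=\int_0^1\big(c+\rho(v-c)+\rho'\eta\big)^{\theta-1}d\rho',\qquad p(v)=\int_0^1M_\rho(v)\,d\rho .
$$
Since $(v-c)\eta=c^2$, we have $D=\nu\theta c^2p$. Also, $1-c^\theta=\theta\eta M_0$ and $d^\theta-v^\theta=\theta\eta M_1$. Therefore
$$
Y=\theta\big[\nu c(1+c)p+\eta M_0\big],\qquad X=\theta\eta\big[\nu c(1+\tfrac vd)p-M_1\big].
$$
The quantity $c+\rho(v-c)+\rho'\eta$ increases with $\rho$. Its derivative in $v$ is $\rho+(1-\rho-\rho')\eta^2\ge0$. As $\theta\le1$,
\begin{equation}\label{mono}
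M_1\le p\le M_0,\qquad p\text{ and }M_0\text{ are nonincreasing in }v .
\end{equation}
Comparing the integrands also shows that
\begin{equation}\label{mono2}
M_1(r-1)\le(1-\tfrac1r)^{\theta-1}M_1(r).
\end{equation}

\step{Normalization.} Set $s=1/r$ and $h=\eta(v_r)$, so that $0<s,h<1$ and $r+1=h+1/h$. Let
\begin{gather*}
\Lambda_1=\frac{(1+h^2)^2(2-h)}{h(1+h)},\qquad\Lambda_2=\frac{(1+h^2)^2}{1-h^2},\qquad q=\frac{r(r^2+r+1)}{(r+1)^2(r-1)},\\
\varrho=(1-s)(1-s+s^2),\qquad E=(1-s)\Big(2-\frac{s^2}{1-s+s^2}\Big).
\end{gather*}
Here $q>1$ and $\varrho<1$ are the values of $d(d-1)$ at $v=r$ and $v=r-1$, divided by its value $r(r-1)$ at $v_r$. The number $E$ is the value of $c(1+v/d)$ at $v=r-1$.

We define $\widetilde K$ by $K=\theta r(r+1)^{-2}(r(r-1))^{-\kappa}\widetilde K$. Then
\begin{align*}
\widetilde K={}&\nu\Lambda_1p(v_r)+\Lambda_2M_0(v_r)+(1-s^2)^2\varrho^{-\kappa}\big[\nu E\,p(r-1)-M_1(r-1)\big]\\
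&-q^{-\kappa}\Big[\nu\big(r(1+c)+c(1+\tfrac rd)\big)p+M_0-M_1\Big],
\end{align*}
where functions without an argument are evaluated at $v=r$.

\step{Eliminating $\theta$.} First, $r(1+c)+c(1+\frac rd)\le\frac{r(2r+3)}{r+1}$. By concavity,
$$
q^{-\kappa}\le q^{-3/4}\le1-\frac34\Big(1-\frac1q\Big)=1-\frac{3(2r+1)}{4r(r^2+r+1)} .
$$
Since $(2r+1)(2r+3)\ge4(r^2+r+1)$, these two bounds give
$$
q^{-\kappa}\big(r(1+c)+c(1+\tfrac rd)\big)\le2r+\frac{r-3}{r+1}.
$$
Next, let $\Gamma=(1-s^2)^2\varrho^{-3/4}$. From $(1-s)^4\le\varrho\le1$, we get
$$
\Gamma\le(1-s^2)^2\varrho^{-\kappa}\le\Gamma(1-s)^{-\theta}.
$$
Combining these inequalities with \eqref{mono} and \eqref{mono2},
\begin{equation}\label{Ktilde}
\widetilde K\ge\nu Jp+(\Lambda_2-q^{-\kappa})M_0-\Big(\frac\Gamma{1-s}-q^{-\kappa}\Big)M_1,
\end{equation}
where
$$
J=\Lambda_1-2r-\frac{r-3}{r+1}+\Gamma E .
$$
Lemma~\ref{lemelem} below states that $J\ge0$ and $J+\Lambda_2>\Gamma/(1-s)$. Note also that $\Lambda_2>1>q^{-\kappa}$. If $\Gamma/(1-s)\le q^{-\kappa}$, the right-hand side of \eqref{Ktilde} is thus positive. Otherwise, by \eqref{mono} and $\nu\geq1$, it is at least $p\,(J+\Lambda_2-\Gamma/(1-s))>0$.
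\end{proof}

\begin{lemma}\label{lemelem}
For all $r>1$, we have $J\ge0$ and $J+\Lambda_2>\Gamma/(1-s)$.
\end{lemma}

\begin{proof}
\noindent\underline{Bounds on $\Lambda_1$ and $\Lambda_2$.} Substituting $r=h-1+1/h$ and expanding,
\begin{align*}
(1+h)\big[(r+1)(\Lambda_1-2r+1)-2\big]={}&(1-h)(3-3h+4h^2-h^3+h^4),\\
(1-h^2)\big[r(\Lambda_1+\Lambda_2-2r)-3\big]={}&2(1-\tfrac{11}4h+h^2)^2+h^2(\tfrac78-3h+4h^2)\\
&+h^4(3-3h+h^2).
\end{align*}
Both right-hand sides are positive on $(0,1)$. Hence
\begin{equation}\label{Lambda}
\Lambda_1\ge2r-1+\frac2{r+1},\qquad\Lambda_1+\Lambda_2\ge2r+3s .
\end{equation}

\step{Bounds on $\Gamma$ and $E$.} We have
$$
\Gamma^4=\frac{(1+s)^8(1-s)^5}{(1-s+s^2)^3}=\frac{(1+s)^{11}(1-s)^5}{(1+s^3)^3}.
$$
Since $(1+s)^2\le4(1-s+s^2)$ and $(1+s)^2(1-s)\le\frac{32}{27}$, the first expression gives $\Gamma^4\le81(1-s)^4$. If $s\le\frac12$, then $(1+s^3)^3\le1+s$ and $(1+s)^2(1-s)\ge1$, so the second gives $\Gamma\geq1$. In summary,
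$$
\Gamma\le3(1-s),\qquad\Gamma\ge1\ \text{ if }s\le\tfrac12 .
$$
Moreover, $E\ge0$ and $2-2s-s^2\le E\le2-2s$.

\step{The first inequality.} By \eqref{Lambda}, $J\ge\frac{6s}{1+s}-2+\Gamma E$. This is nonnegative if $s\ge\frac12$. If $s\le\frac12$, it is at least $4s-2s-s^2>0$.

\step{The second inequality.} Let $\Psi=\frac1{1-s}-E$. By \eqref{Lambda},
\begin{equation}\label{second}
J+\Lambda_2-\frac\Gamma{1-s}\ge3s-1+\frac{4s}{1+s}-\Gamma\Psi .
\end{equation}
If $\Psi<0$, then $2(1-s)^2>1$, so that $s<\frac13$ and $\Gamma\ge1$. Hence $\Gamma\Psi\le\Psi\le-1+4s$, and the right-hand side of \eqref{second} is at least $2s$.

If $\Psi\ge0$, then $\Gamma\Psi\le3-3(1-s)E$. The right-hand side of \eqref{second} is then at least
$$
3(1-s)E+3s-\frac4{1+s}=\frac{(1+s)(1-2s)(2-3s)+3s^3(1-s)^2}{1+s^3}.
$$
The first term of the numerator is negative only for $s\in(\frac12,\frac23)$. On that interval it is at least $-\frac53\cdot\frac1{24}$, while the second term is at least $\frac3{32}>\frac5{72}$.
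\end{proof}

\subsection{Odd perturbations}

\begin{lemma}\label{lemodd}
If $\beta=0$, then $\Re\Sigma^-(i\xi)\ge\frac16$ for all $\xi\in\R$.
\end{lemma}

\begin{proof}
Here $\kappa=1$ and $D=2c^2$, so that
$$
\tau_a=a+\frac{2c^2}a,\qquad\tau_b=b+\frac{2c^2}b,\qquad\tau_c=-c,\qquad\tau_d=d-\frac{2c^2}d .
$$
We apply \eqref{pairs} without subtracting a square. The constant term is $(-4c^2)(-2c)$, and
$$
\int_0^18c^3G\,du=\int_0^1\Big(\frac8{1+u+u^2}-\frac8{(1+u)^2}\Big)du=\frac{8\pi}{3\sqrt3}-4>\frac56 .
$$
The coefficient of $\varphi_{mm'}$ is $mm'(\tau_m+\tau_{m'})$ if the pair contains $d$, and its opposite otherwise. Passing to the variable \eqref{vparam} and then to the ratio $r$, these terms contribute
$$
\int_1^\infty(K_{bd}-K_{ab}+K_{cd}-K_{ac})(r)\,(1-\cos(\xi\log r))\,dr,
$$
where, with $h$ as above,
\begin{align*}
K_{bd}&=\frac{\frac{r+1}{r-1}+\frac{2(r-1)h}r}{\sqrt{(r+1)^2-4}},&K_{ab}&=\frac1r+\frac3{r^2+r+1},\\
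K_{cd}&=\frac{(r-2)\,\mathbf 1_{r>3}}{r\sqrt{(r-1)^2-4}},&K_{ac}&=\frac{(r-1)(r^2-r+2)}{r^2(r^2-r+1)} .
\end{align*}
To justify this, restrict first to $u>1/R$. The four integrals then stop at points of $[R,R+2]$, and each density is $O(1/r)$. Replacing these endpoints by $R$ costs $O(1/R)$, and we let $R\to\infty$.

Since $h\ge\frac1{r+1}$ and $(r+1)((r+1)^2-4)^{-1/2}\ge1+\frac2{(r+1)^2}$,
$$
K_{bd}-K_{ab}\ge\frac{3(r^2+1)}{r(r-1)(r+1)^2}-\frac3{r^2+r+1}\ge\frac6{r(r-1)(r+1)^2}>0 .
$$
Also, $K_{ac}\le(r-\frac23)/r^2$. We distinguish three ranges.

If $r\le2$, then $(r-1)(r-\frac23)(r+1)^2/r\le6$, because the left-hand side is increasing and equals $6$ at $r=2$. Hence $K_{bd}-K_{ab}\ge K_{ac}$.

If $2\le r\le3$, then $K_{ac}\le\frac13$.

If $r>3$, then $K_{cd}\ge K_{ac}$. Indeed, $(r-1)\sqrt{(r-1)^2-4}\le r^2-2r-1$, and
$$
r(r-2)(r^2-r+1)-(r^2-r+2)(r^2-2r-1)=r+2>0 .
$$

The total kernel is therefore at least $-\frac13\mathbf 1_{[2,3]}$, which gives $\Re\Sigma^-(i\xi)\ge\frac56-\frac23$.
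\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem~\ref{thmlinear}]
For $-\frac34<\beta\le0$, the bound \eqref{S} follows from \eqref{lowerbound} and Lemma~\ref{lemK}. It remains to perturb $\beta=0$. Lemma~\ref{lemgarding} takes care of large $|\xi|$, uniformly for small $\beta$.

For every $\beta$, the function $\Re\Sigma(i\xi)$ is even and vanishes at $0$. Hence $\xi^{-2}\Re\Sigma(i\xi)$ extends to a continuous function of $(\xi,\beta)$. This function and $\Re\Sigma^-(i\xi)$ are positive for $\beta=0$. They remain positive on a compact set of $\xi$ when $\beta$ is small.
\end{proof}

The zero of $\Sigma$ at the origin reflects the existence of KZ spectra with nearby fluxes. Since the flux is positive, we can avoid it by shifting the line to the right.

\begin{corollary}\label{corshift}
Assume \eqref{S}. For every small enough $z>0$,
\begin{equation}\label{coercive}
\Re\Sigma(z+i\xi)\sim|\Sigma(z+i\xi)|\sim\langle\xi\rangle^{2\sigma}.
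\end{equation}
If $|\beta|<\beta_*$, the same is true of $\Sigma^-$.
\end{corollary}

\begin{proof}
By Lemma~\ref{lemgarding}, it suffices to prove positivity for $\xi$ in a compact set independent of $z$. The function $\Re\Sigma'(i\xi)$ is even, so that \eqref{origin} and \eqref{S} give, on this set,
$$
\Re\Sigma(z+i\xi)\ge C^{-1}\xi^2+z(3P-C\xi^2)-Cz^2 .
$$
This is positive for small $z>0$. For $\Sigma^-$, continuity is enough.
\end{proof}

\section{The linearized flow in weighted spaces}\label{seclinear}

From now on, we fix $z\in(0,\frac18)$ such that \eqref{coercive} holds and
$$
\delta:=\frac z\lambda<\frac12-\gamma .
$$
If the data are not even, we split functions into even and odd parts. This diagonalizes $L$, and both symbols satisfy \eqref{coercive}. We will use the spaces
$$
V=H^{1+\sigma}_z,\qquad V_-=H^{1-\sigma}_z,\qquad H=H^1_{z-\lambda/2}.
$$
The operator $L_z=e^{-zx}Le^{zx}$ is the Fourier multiplier with symbol $-\Sigma(z+i\xi)$. In particular, $L$ maps $V$ to $V_-$.

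\begin{lemma}\label{lemlinear}
Let $F$ and $t\partial_tF$ belong to $L^2(0,T;V_-)$. The problem
\begin{equation}\label{lineq}
e^{\lambda x}\partial_tg=Lg+F,\qquad g(0)=0
\end{equation}
has a unique solution in $L^2(0,T;V)\cap C([0,T];H)$. Uniformly in $T$,
$$
\sum_{j=0}^1\|(t\partial_t)^jg\|_{L^2(0,T;V)\cap L^\infty(0,T;H)}\lesssim\sum_{j=0}^1\|(t\partial_t)^jF\|_{L^2(0,T;V_-)}.
$$
\end{lemma}

\begin{proof}
\noindent\underline{The energy estimate.} We use the theorem of J.-L.~Lions \cite[Chapter 3]{LM}. Let $\mathcal V\subset\mathcal H$ be a dense and continuous embedding of separable Hilbert spaces. Let $\mathfrak a$ be a bounded bilinear form on $\mathcal V$ such that $\mathfrak a(h,h)+\|h\|_{\mathcal H}^2\gtrsim\|h\|^2_{\mathcal V}$. Then, for any source in $L^2(0,T;\mathcal V')$, the associated parabolic problem with zero data has a unique solution in $L^2(0,T;\mathcal V)$. This solution is continuous in $\mathcal H$ and satisfies the energy identity.

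We take $\mathcal H=L^2(e^{\lambda x}dx)$, $\mathcal V=H^\sigma\cap\mathcal H$ and $\mathfrak a(h,h')=-\int h'L_zh\,dx$. By \eqref{coercive}, $\mathfrak a(h,h)\gtrsim\|h\|_{H^\sigma}^2$. With $h=e^{-zx}g$ and $F_z=e^{-zx}F$, problem \eqref{lineq} becomes $e^{\lambda x}\partial_th=L_zh+F_z$. The energy identity gives
\begin{equation}\label{energy}
\|h\|_{L^\infty(0,T;\mathcal H)}+\|h\|_{L^2(0,T;H^\sigma)}\lesssim\|F_z\|_{L^2(0,T;H^{-\sigma})}.
\end{equation}

\step{Derivative in $x$.} Denote by a superscript $y$ the translation by $y$ in $x$. The quotient $(h^y-h)/y$ solves the same problem as $h$, with the source
$$
\frac{e^{-\lambda y}-1}y\,(L_zh^y+F_z^y)+\frac{F_z^y-F_z}y .
$$
Applying \eqref{energy} and letting $y\to0$,
\begin{equation}\label{energy1}
\|g\|_{L^2(0,T;V)\cap L^\infty(0,T;H)}\lesssim\|F\|_{L^2(0,T;V_-)}.
\end{equation}
The function $\partial_xh$ solves the problem with source $\partial_xF_z-\lambda(L_zh+F_z)$, so that $g$ is continuous in $H$.

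\step{Derivative in $t$.} For $\frac12<\vartheta<1$, let $g^\vartheta(t)=g(\vartheta t)$. The quotient $(g^\vartheta-g)/(\vartheta-1)$ solves \eqref{lineq} with the source
$$
Lg^\vartheta+F^\vartheta+\frac{F^\vartheta-F}{\vartheta-1}.
$$
We apply \eqref{energy1} and let $\vartheta\to1$.
\end{proof}

The norm of $V$ is strong at low frequencies, and that of $H$ at high frequencies. Splitting the line at the point where $e^{\lambda x}=t$, we see that
\begin{equation}\label{UVH}
t^{-\delta}\|g\|_U\lesssim\|g\|_V+t^{-1/2}\|g\|_H\qquad\text{for all }t>0 .
\end{equation}
This suggests the following norms. With $W(T)=T^{1/2-\delta}(1+T)^{-\gamma}$, let
\begin{align*}
\|f\|_{\mathcal Z}&=\sup_{T>0}\frac1{W(T)}\sum_{j=0}^1\Big(\|(t\partial_t)^jf\|_{L^2(0,T;V)}+\|t^{-\delta}(t\partial_t)^jf\|_{L^2(0,T;U)}\Big),\\
\|F\|_{\mathcal Y}&=\sup_{T>0}\frac1{W(T)}\sum_{j=0}^1\|(t\partial_t)^jF\|_{L^2(0,T;V_-)}.
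\end{align*}
Since $\delta+\gamma<\frac12$,
\begin{equation}\label{Wint}
\int_0^TW(t)^2\,\frac{dt}t\lesssim W(T)^2 .
\end{equation}
By Lemma~\ref{lemlinear}, \eqref{UVH} and \eqref{Wint}, the solution operator $\mathcal S:F\mapsto g$ of \eqref{lineq} satisfies
\begin{equation}\label{SYZ}
\|\mathcal SF\|_{\mathcal Z}\lesssim\|F\|_{\mathcal Y}.
\end{equation}
Finally, the Sobolev inequality in time on $[t/2,t]$ gives
\begin{equation}\label{pointwise}
t^\delta\|f(t)\|_V+\|f(t)\|_U\lesssim(1+t)^{-\gamma}\|f\|_{\mathcal Z}.
\end{equation}

\section{Global solutions near the direct cascade}\label{secnonlinear}

\subsection{Estimates on the nonlinear terms}

We write
$$
\mathcal N(f)=\mathcal Q(1+f)-Lf=\mathcal N_2(f,f)+\mathcal N_3(f,f,f),
$$
with $\mathcal N_2$ bilinear and $\mathcal N_3$ trilinear. These operators have the same order as $L$, and the dissipation is just strong enough to control them.

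\begin{lemma}\label{lemmulti}
For $j=2,3$,
\begin{equation}\label{tame}
\|\mathcal N_j(f^1,\dots,f^j)\|_{V_-}\lesssim\sum_i\|f^i\|_V\prod_{l\ne i}\|f^l\|_U .
\end{equation}
If $\|f\|_U\le1$ and $\|\tilde f\|_U\le1$, then
\begin{equation}\label{difference}
\|\mathcal N(f)-\mathcal N(\tilde f)\|_{H^{-\sigma}_z}\lesssim(\|f\|_U+\|\tilde f\|_U)\,\|f-\tilde f\|_{H^\sigma_z}.
\end{equation}
\end{lemma}

\begin{proof}
After conjugation by $e^{zx}$, the operator $\mathcal R$ multiplies the Fourier transform of $\Theta_u$ by $B(1-z-i\xi)$ (or its odd version) and integrates against $G\,du$. The Cauchy--Schwarz inequality and Lemma~\ref{lemgarding} give, for $s=0,1$,
\begin{equation}\label{Rbound}
\|\mathcal R\Theta\|_{H^{s-\sigma}_z}\lesssim\|\Theta\|_{L^2(G\,du;H^s_z)}.
\end{equation}
Similarly, \eqref{frac} and Plancherel's theorem give
\begin{equation}\label{adbound}
\|f_a-f_d\|_{L^2(G\,du;H^s_z)}\lesssim\|f\|_{H^{s+\sigma}_z}.
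\end{equation}

By \eqref{Tsplit}, the nonlinear part of $\mathcal T_u[1+f]$ is a sum of monomials of two types. Those of the first type are $a^\nu(f_a-f_d)$ times one or two factors $f_m$. Those of the second type are products of two or three factors $f_m$, with a coefficient $O(u)$. We have
$$
\|f_m\|_{H^s_z}=m^z\|f\|_{H^s_z}\lesssim\|f\|_{H^s_z},\qquad\|f_m\|_U=\|f\|_U,\qquad\int_0^1u^2G\,du<\infty,
$$
as well as the product estimate $\|fg\|_{H^s_z}\lesssim\|f\|_{H^s_z}\|g\|_U$ for $s=0,1$.

To prove \eqref{tame}, we use \eqref{Rbound} with $s=1$. In a monomial of the first type, we estimate $f_a-f_d$ by \eqref{adbound} and the other factors in $U$. In a monomial of the second type, we estimate any one factor in $H^1_z$ and the others in $U$.

To prove \eqref{difference}, we take $s=0$ and put the weighted norm on the factor $f-\tilde f$. The only new case is a monomial of the first type in which $f-\tilde f$ is not the factor carrying the difference between $a$ and $d$. But $\|f_a-f_d\|_{L^\infty}\lesssim u\|f\|_U$, and likewise for $\tilde f$, since $\log(d/a)\sim u^2$. Such a monomial is thus bounded like those of the second type.
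\end{proof}

It follows that
\begin{equation}\label{NZY}
\|\mathcal N_j(f^1,\dots,f^j)\|_{\mathcal Y}\lesssim\prod_i\|f^i\|_{\mathcal Z}.
\end{equation}
Indeed, after applying $(t\partial_t)^0$ or $t\partial_t$ and using \eqref{tame}, at most one factor is differentiated in time. We estimate this factor (any factor, if there is none) in $L^2$ in time, and the others by \eqref{pointwise}. If this factor is measured in $U$, the factor measured in $V$ supplies the weight $t^{-\delta}$.

\subsection{Proof of Theorem~\ref{thmmain}}

\noindent\underline{Removing the data ahead of the front.} Let $\chi$ be smooth, with $\chi=0$ on $(-\infty,0]$ and $\chi=1$ on $[1,\infty)$. Set
$$
f^\flat(t,x)=f_0(x)\,\chi(x-\lambda^{-1}\log t),\qquad F^\flat=Lf^\flat-e^{\lambda x}\partial_tf^\flat .
$$
On any compact set, $f^\flat(t)=f_0$ for small $t$. The function $f^\flat$ is supported where $e^{\lambda x}\ge t$, and its time derivatives where $e^{\lambda x}\sim t$. Hence \eqref{data} gives, for $j=0,1$,
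\begin{align*}
\|(t\partial_t)^jf^\flat\|_{H^2_z}+\|(t\partial_t)^j(e^{\lambda x}\partial_tf^\flat)\|_{H^2_z}+t^{-\delta}\|(t\partial_t)^jf^\flat\|_U\lesssim\varepsilon\,t^{-\delta}(1+t)^{-\gamma}.
\end{align*}
By \eqref{Wint}, $\|f^\flat\|_{\mathcal Z}+\|F^\flat\|_{\mathcal Y}\lesssim\varepsilon$.

\step{Existence.} We look for $f=f^\flat+g$, where
$$
g=\mathcal S\big(F^\flat+\mathcal N(f^\flat+g)\big).
$$
By \eqref{SYZ} and \eqref{NZY}, the right-hand side is a contraction on a ball of radius $C\varepsilon$ in $\mathcal Z$, if $\varepsilon_0$ is small. We obtain a function $f$ such that
$$
e^{\lambda x}\partial_tf=\mathcal Q(1+f),\qquad\|f\|_{\mathcal Z}\lesssim\varepsilon .
$$
It is bounded in $U$ by \eqref{pointwise}, and it attains the data $f_0$ because $g(t)\to0$ in $H$ as $t\to0$. Thus $1+f$ is a global solution. Condition \eqref{BC} holds since $f\in L^2(0,T;V)$.

\step{Decay.} We have $|f(t,x)|\lesssim\min(\|f(t)\|_U,e^{zx}\|f(t)\|_V)$. By \eqref{pointwise},
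\begin{equation}\label{fdecay}
|f(t,x)|\lesssim\omega_*(t,x):=\frac\varepsilon{(1+t)^\gamma}\min\Big(1,\frac{e^{\lambda x}}t\Big)^\delta .
\end{equation}
In particular, $n>0$. In the formula \eqref{flux} for $\Pi(t,x)$, the function $f$ is only evaluated to the left of $x+\log(3/u)$. On the support of the integrand, we therefore have $|\mathcal T_u[1+f]-D|\lesssim u^{-z}\omega_*(t,x)$. Hence
$$
|\Pi(t,x)-P|\lesssim\omega_*(t,x)\int_0^1G\,u^{2-z}\log(2/u)\,du\lesssim\omega_*(t,x).
$$
Together with \eqref{fdecay}, this is \eqref{decay}.

\step{Uniqueness.} Let $f$ and $\tilde f$ have the same data, be bounded by $\varepsilon_1$ in $U$, and satisfy \eqref{BC}. Then $h=e^{-zx}(f-\tilde f)$ belongs to $L^2(0,T;H^1)$, and
$$
e^{\lambda x}h(t)=\int_0^t(L_zh+F_z)\,dt',\qquad F_z=e^{-zx}\big(\mathcal N(f)-\mathcal N(\tilde f)\big).
$$
By \eqref{difference}, $\|F_z\|_{H^{-\sigma}}\lesssim\varepsilon_1\|h\|_{H^\sigma}$. In particular, $e^{\lambda x}h$ is bounded in $H^{-\sigma}$ on $[0,T]$. Pairing it with smooth truncations of $h$ gives
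$$
\|h\|_{\mathcal H}^2\lesssim\|e^{\lambda x}h\|_{H^{-\sigma}}\|h\|_{H^\sigma}.
$$
Therefore $h\in L^2(0,T;\mathcal V)$, and $h$ is the solution given by Lions' theorem. Estimate \eqref{energy} yields
$$
\|h\|_{L^2(0,T;H^\sigma)}\lesssim\varepsilon_1\|h\|_{L^2(0,T;H^\sigma)} .
$$
We fix $\varepsilon_1$ so small that this forces $h=0$. We then reduce $\varepsilon_0$ so that the solution constructed above is bounded by $\varepsilon_1$ in $U$. \qed

\subsection{Proof of Corollary~\ref{corfront}}

Apply Theorem~\ref{thmmain} with $\gamma=0$ and $f_0=\rho-1$. The transformations $f\mapsto f(e^{\lambda y}t,x+y)$, $y\in\R$, preserve equation \eqref{Neq}, the data and the uniqueness class. They therefore leave $f$ invariant, which means that $1+f=\Phi(\omega^\lambda/t)$. The limit of $\Phi$ at $0$ is given by \eqref{decay}, and its limit at $\infty$ by the initial condition. \qed

\end{document}
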